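\documentclass[reqno,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\sumprim}{\sideset{}{^*}\sum}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

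\begin{document}

\title{A subconvex bound for the twisted standard $L$-series of genus $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We break the convexity bound in the level aspect for the central value of the standard $L$-series of a Siegel eigenform of genus~$2$, twisted by an elliptic newform of prime level. The bound comes from a variance estimate for the first moment of $\GL_5\times\GL_2$ $L$-series, which also gives an asymptotic formula for this moment at almost all prime levels. The main step is square root cancellation, on average over the modulus, in sums of $\GL_5$ Hecke eigenvalues against Kloosterman sums.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we establish a subconvex bound for the central values of the $L$-series of degree $10$ that arise when the standard $L$-series of a Siegel eigenform of genus $2$ is twisted by elliptic newforms of large prime level.

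Let $F$ be a cuspidal eigenform of weight $k$ for the full Siegel modular group $\Sp_2(\ZZ)$ that does not lie in the Maa\ss\ space. Krieg and Raum \cite{KR} obtained the functional equation of all Dirichlet twists of its spinor $L$-series. They used the Rankin convolution $\sum_m\langle\phi_m,\psi_m\rangle m^{-s}$ of Kohnen and Skoruppa \cite{KS}, together with a non-vanishing result for the Fourier-Jacobi coefficients $\phi_p$ of prime index. With this functional equation as one input, Pitale, Saha and Schmidt \cite{PSS} transferred $F$ to $\GL_4$ and to $\GL_5$. Continuation and functional equation are therefore known for all twists, and the next questions concern the size and the non-vanishing of their central values. Of special interest is the twist $L(s,F\times f)$ of the standard $L$-series by an elliptic newform $f$. Indeed, the refined Gan-Gross-Prasad conjecture \cite{Xu} predicts that $p^{1-k}\langle\phi_p,\phi_p\rangle$ is essentially the mean value of $L(\frac12,F\times f)$ over the newforms of weight $2k-2$ and level $p$, see \cite{PPSS}.

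If $\Pi$ is a fixed automorphic representation of $\GL_r$ and $f$ has level $p$, the convexity bound is $L(\frac12,\Pi\times f)\ll p^{r/4+\eps}$. For $r=2$ it was broken by Kowalski, Michel and VanderKam \cite{KMV}. For self-dual $\Pi$ and $r=3$, Li \cite{Li} combined a first moment with Lapid's positivity theorem \cite{La} to treat the spectral aspect. Moments in the level aspect that involve $\GL_3\times\GL_2$ were studied by Blomer and Khan \cite{BK} and by Yang \cite{Ya1}. For $r=4$ there is the reciprocity formula of Blomer, Li and Miller \cite{BLM}. The case $r=5$ is the first in which the convexity bound for a single $f$ exceeds the size of the whole family by a power of $p$. Here the fifth moment of $L(\frac12,f)$, which corresponds to an Eisenstein series $\Pi$, was bounded by K\i ral and Young \cite{KY1}, see also \cite{BK,Ya2}. These proofs split off one factor $L(\frac12,f)$, which is impossible for a cusp form. To our knowledge, no subconvex bound in the level aspect was known for any cuspidal $\Pi$ on $\GL_5$.

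We treat this case. Write $H_\kappa(p)$ for the set of normalized newforms of weight $\kappa$ for $\Gamma_0(p)$, and $\omega_f=p^{-1+o(1)}$ for the harmonic weight \eqref{eq:weight}. The letter $p$ always denotes a prime, and all $L$-series have their center at $s=\frac12$.

\begin{theorem}[Main Theorem]
Let $F$ be a cuspidal Siegel eigenform for $\Sp_2(\ZZ)$ outside the Maa\ss\ space, and let $\kappa\ge4$ be even. There is a constant $c_F>0$ such that
\begin{gather}
\label{eq:main}
 \sum_{p\le P}\Big|\sum_{f\in H_\kappa(p)}\omega_f\,L(\tfrac12,F\times f)-c_F\Big|^2\ll_{F,\kappa,\eps}P^{1/3+\eps}.
\end{gather}
For every prime $p$ and every $f\in H_\kappa(p)$, we have
\begin{gather*}
 L(\tfrac12,F\times f)\ll_{F,\kappa,\eps}p^{5/4-1/12+\eps}.
\end{gather*}
For all but $O(P^{1/3+\eps})$ primes $p\le P$, there is an $f\in H_\kappa(p)$ with $L(\frac12,F\times f)\ne0$.
\end{theorem}

The same holds for every self-dual cusp form on $\GL_5$ that is unramified and tempered at all primes, for instance for the symmetric fourth power of an elliptic eigenform of level one (Theorem~\ref{thm:general}). One expects \eqref{eq:main} with $P^\eps$ on the right hand side, and we do not reach this. Our application to the norms $\langle\phi_p,\phi_p\rangle$, Corollary~\ref{cor:FJ}, assumes the conjecture in \cite{Xu}. All other results are unconditional.

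The argument is arranged as follows. Section~\ref{sec:L} collects what we need about $L$-series and the Petersson formula. In Section~\ref{sec:periods}, two applications of Bessel's inequality give a mean square bound for a unipotent period on $\GL_5$. In Section~\ref{sec:kloosterman}, this period is unfolded into sums of Hecke eigenvalues against Kloosterman sums of modulus about $C$ and length $C^2$. Such sums are too short for Voronoi summation to help, but the resulting Theorem~\ref{thm:kloosterman} saves a factor $C$ over the large sieve. These two sections contain the new idea. The two halves of an unbalanced approximate functional equation are estimated in Sections~\ref{sec:first} and~\ref{sec:second}, and Section~\ref{sec:final} combines them.

Unipotent groups of the shape used in Section~\ref{sec:periods} occur in Jacquet and Shalika's work on the exterior square \cite{JS}, and the first step in the proof of Proposition~\ref{prop:period} is an exchange of roots in the sense of \cite{GRS}. Section~\ref{sec:second} uses only classical large sieve techniques. The passage from a first moment to a single value by positivity is the one in \cite{Li}.

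\section{Twisted $L$-series of degree five}
\label{sec:L}

Throughout, $\Pi$ is a cuspidal automorphic representation of $\GL_5$ over $\QQ$ with trivial central character that is unramified and tempered at every prime. We impose no condition on $\Pi_\infty$. We fix an even $\kappa\ge4$. Implied constants may depend on $\Pi$, $\kappa$ and $\eps$, and $\eps>0$ may change from line to line. We set $e(x):=e^{2\pi ix}$, and $S(a,b;c)$ is the Kloosterman sum. For $P\ge1$ and a function $G$ on the primes, put
\begin{gather*}
 \|G\|_P:=\Big(\sum_{P<p\le2P}|G(p)|^2\Big)^{1/2}.
\end{gather*}

A \emph{cutoff} is a smooth function supported in $[1,4]$. A bound for an expression that is linear in a cutoff $w$ is understood to contain a factor $\|w\|_{C^j}$, with $j$ depending only on $\Pi$, $\kappa$ and $\eps$. Suppose that $G(x,y)$ is smooth on $\RR\times[1,2]$, vanishes for $x\notin[1,4]$, and has derivatives of each order $O(1)$. Extending $G$ smoothly in $y$ and expanding it in a Fourier series, we get $G(x,y)=\sum_{\nu\in\ZZ}e(\nu y/4)w_\nu(x)$ with $\sum_\nu\|w_\nu\|_{C^j}\ll_j1$. We refer to this as \emph{separation of variables}.

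Let $x_1,\dots,x_5$ be the Satake parameters of $\Pi$ at a prime $\ell$. The multiplicative function $A(n_1,n_2)$ is defined by the Schur polynomials $A(\ell^i,\ell^j):=s_{(i+j,j)}(x_1,\dots,x_5)$. We have $A(n_1,n_2)\ll(n_1n_2)^\eps$, and the contragredient $\wt\Pi$ has the coefficients $\ov A$. We write $A(m):=A(m,1)$. Whenever $n_1$ and $n_2$ are summation variables, we abbreviate
\begin{gather*}
 n:=n_1n_2^2 .
\end{gather*}

\begin{lemma}
\label{la:mainterm}
The series $E(s):=\sum_mA(1,m)m^{-s}$ continues holomorphically to $\Re s>\frac12$, with polynomial growth in closed vertical strips. The value $c_\Pi:=E(1)$ is not zero.
\end{lemma}

\begin{proof}
Let $e_i$ be the elementary symmetric polynomials in $x_1,\dots,x_5$. The Pfaffian resolution \cite{BE} of the coordinate ring of the Grassmannian of planes in five-space gives
\begin{gather*}
 \sum_{j\ge0}s_{(j,j)}\,t^j=(1-e_4t^2+e_1e_5t^3-e_5^2t^5)\prod_{i<j}(1-x_ix_jt)^{-1}.
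\end{gather*}
Since $e_5=1$ and $e_4=\ov{e_1}$, we obtain
\begin{gather*}
 E(s)=L(s,\Pi,\wedge^2)\prod_\ell\big(1-\ov{A(\ell)}\ell^{-2s}+A(\ell)\ell^{-3s}-\ell^{-5s}\big).
\end{gather*}
The product converges absolutely for $\Re s>\frac12$. At $s=1$ each factor has real part at least $1-\frac1{32}-\frac58>0$. The exterior square $L$-series is entire because $5$ is odd \cite{Ki1}. It grows polynomially in vertical strips by \cite{GS} and the Phragm\'en-Lindel\"of principle, and it does not vanish at $s=1$ \cite{Sh}.
\end{proof}

We write $\sum^*_{\chi(q)}$ for a sum over the primitive characters modulo $q$. For $Q,T\ge1$, Gallagher's large sieve inequality \cite{Ga} states that
\begin{gather}
\label{eq:sieve}
 \sum_{q\le Q}\,\sumprim_{\chi(q)}\int_{-T}^T\Big|\sum_{m\le M}a_m\chi(m)m^{it}\Big|^2dt\ll(Q^2T+M)\sum_{m\le M}|a_m|^2 .
\end{gather}
For the facts on Rankin-Selberg $L$-series used below, see \cite{Co}.

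\begin{lemma}
\label{la:meansquare}
For $Q,T\ge1$, $M>0$ and a cutoff $w$, we have
\begin{gather*}
 \sum_{q\le Q}\,\sumprim_{\chi(q)}\int_{-T}^T\Big|\sum_m\frac{A(m)\chi(m)}{m^{1/2-it}}\,w\Big(\frac mM\Big)\Big|^2dt\ll(QT)^\eps\Big(Q^2T+\frac{(QT)^5}M\Big).
\end{gather*}
\end{lemma}

\begin{proof}
We may assume that $M\ge\frac14$. The entire function $L(s,\Pi\otimes\chi)$ equals $\gamma_\chi(s)L(1-s,\wt\Pi\otimes\ov\chi)$. Here $\gamma_\chi$ is holomorphic for $\Re s\le\frac12$, has modulus one for $\Re s=\frac12$, and is $O_\sigma\big((q(1+|s|))^{5(1/2-\sigma)}\big)$ for $\Re s=\sigma\le\frac12$. Let $\wt w$ be the Mellin transform of $w$. For $B\ge1$ the inner sum equals
\begin{gather*}
 \frac1{2\pi i}\int_{\Re u=-B}\wt w(u)M^u\gamma_\chi(\tfrac12-it+u)\sum_m\ov{A(m)\chi(m)}\,m^{-1/2-it+u}\,du .
\end{gather*}
Set $M':=(2QT)^\eps(1+(QT)^5/M)$. The terms $m>M'$ contribute $O(M'(2QT)^{-\eps B})$, which is $O(1)$ for large $B$. For the other terms, move the contour to $\Re u=0$ and apply Minkowski's inequality and \eqref{eq:sieve}.
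\end{proof}

\subsection{Twists by elliptic newforms}

Write a cusp form of weight $\kappa$ for $\Gamma_0(p)$ as $g=\sum_m\rho_g(m)m^{(\kappa-1)/2}e(mz)$, and set
\begin{gather}
\label{eq:weight}
 \omega_g:=\frac{\Gamma(\kappa-1)}{(4\pi)^{\kappa-1}}\Big(\int_{\Gamma_0(p)\backslash\mathbb H}|g|^2y^{\kappa-2}\,dx\,dy\Big)^{-1}.
\end{gather}
Let $W_p$ be the Fricke involution. If $g$ runs through an orthogonal basis of the space of cusp forms, the Petersson formulas for the pairs of cusps $(\infty,\infty)$ and $(\infty,0)$ read \cite{Iw,KY2}
\begin{align}
\label{eq:pet1}
 \sum_g\omega_g\ov{\rho_g(1)}\rho_g(m)&=\delta_{m,1}+2\pi i^{-\kappa}\sum_{p\mid c}\frac{S(m,1;c)}cJ_{\kappa-1}\Big(\frac{4\pi\sqrt m}c\Big),\\
\label{eq:pet2}
 \sum_g\omega_g\ov{\rho_g(1)}\rho_{g|W_p}(m)&=2\pi i^{-\kappa}\sum_{p\nmid c}\frac{S(m,\ov p;c)}{c\sqrt p}J_{\kappa-1}\Big(\frac{4\pi\sqrt m}{c\sqrt p}\Big),
\end{align}
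where $p\ov p\equiv1\ (c)$. The function $x^{1-\kappa}J_{\kappa-1}(x)$ is entire, and for $x\ge\frac14$ we have
\begin{gather}
\label{eq:bessel}
 J_{\kappa-1}(4\pi x)=x^{-1/2}\sum_\pm e(\pm2x)\,j_\pm(x),\qquad x^ij_\pm^{(i)}(x)\ll_i1 .
\end{gather}

Let $f\in H_\kappa(p)$ and $f|W_p=\eta_ff$. Then $\omega_f^{-1}=(\kappa-1)pL(1,\Sym^2f)/2\pi^2\ll p^{1+\eps}$, see \cite{ILS}. The series
\begin{gather*}
 L(s,\Pi\times f)=\sum_{p\nmid n_2}\sum_{n_1}A(n_1,n_2)\rho_f(n_1)n^{-s}
\end{gather*}
is entire, grows polynomially in vertical strips, and satisfies
\begin{gather}
\label{eq:fe}
 L(s,\Pi\times f)=\eta_f\,p^{5(1/2-s)}\gamma(s)\,L(1-s,\wt\Pi\times f).
\end{gather}
The archimedean factor $\gamma$ depends only on $\Pi$ and $\kappa$. It is holomorphic for $\Re s\le\frac12$ and grows polynomially in vertical strips there.

Given $Y>0$ and a cutoff $w$, we define a linear form on the cusp forms by
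\begin{gather*}
 \cL(g):=\sum_{p\nmid n_2}\sum_{n_1}\frac{A(n_1,n_2)\rho_g(n_1)}{\sqrt n}\,w\Big(\frac nY\Big),
\end{gather*}
and we write $\wt\cL$ for the same form with $\ov A$ in place of $A$.

\begin{lemma}
\label{la:old}
The oldforms contribute $O(1/p)$ to each of the sums $\sum_g\omega_g\ov{\rho_g(1)}\cL(g)$ and $\sum_g\omega_g\ov{\rho_g(1)}\wt\cL(g|W_p)$, uniformly in $Y$.
\end{lemma}

\begin{proof}
The old space is the orthogonal sum of the planes spanned by $g$ and $g|W_p$, where $g$ runs through the finitely many normalized eigenforms of level one. The Gram matrix of this pair is a fixed multiple of $(p+1)\left(\begin{smallmatrix}1&\theta\\\theta&1\end{smallmatrix}\right)$, where $\theta=\sqrt p\,\rho_g(p)/(p+1)$, see \cite[Section~2]{ILS}. By Deligne's bound, $|\theta|\le2\sqrt2/3$, so the inverse matrix has entries $O(1/p)$.

It remains to see that $\cL(g)$ and $\cL(g|W_p)$ are $O(1)$. We have $\rho_{g|W_p}(m)=\sqrt p\,\rho_g(m/p)$. Hence the two corresponding Dirichlet series arise from $L(s,\Pi\times g)$ on replacing the Euler factor at $p$ by
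\begin{gather*}
 \sum_{j\ge0}A(p^j)\rho_g(p^j)p^{-js}\qquad\text{and}\qquad p^{1/2-s}\sum_{j\ge0}A(p^{j+1})\rho_g(p^j)p^{-js}.
\end{gather*}
These functions and the inverse Euler factor are holomorphic and uniformly bounded for $\Re s\ge\frac12$. As $L(s,\Pi\times g)$ is entire, Mellin inversion on $\Re s=\frac12$ gives the claim. The form $\wt\cL$ is treated in the same way.
\end{proof}

\section{Unipotent periods on $\GL_5$}
\label{sec:periods}

In this section, $\varphi$ is any smooth function on $\GL_5(\ZZ)\backslash\GL_5(\RR)$ that is bounded together with all its right derivatives. Let $E_{ij}$ be the matrix units and $u_{ij}(x):=1+xE_{ij}$. We write $\cN_j(\varphi)$ for the sum of the norms $\|\mathcal D\varphi\|_\infty$ over the monomials $\mathcal D$ of degree at most $j$ in the right derivatives $E_{ab}$.

We describe four unipotent groups by the positions of their free entries:
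\begin{align*}
 U_0&:\ 12,\,14,\,15,\,25,\,34,\,35,\,45, & U_1&:\ \text{those of $U_0$, and }24,\\
 U_2&:\ \text{those of $U_0$, and }32, & U_3&:\ 12,\,14,\,15,\,32,\,34,\,35 .
\end{align*}
On each of them, $\psi(u):=e(u_{12}+u_{34}+u_{45})$ is a character, where $u_{12},u_{34},u_{45}$ are the entries of $u$. With the invariant probability measures, set
\begin{gather*}
 \varphi_{U_i}(g):=\int_{U_i(\ZZ)\backslash U_i(\RR)}\varphi(ug)\ov{\psi(u)}\,du,\qquad
 \Lambda_\varphi:=\varphi_{U_1},\quad\cS_\varphi:=\varphi_{U_2},\quad\cF_\varphi:=\varphi_{U_3}.
\end{gather*}

We embed $\SL_2\times\SL_3$ in $\GL_5$ by letting the factors act on the coordinates $(1,3)$ and $(2,4,5)$. Then $U_3$ is the additive group of $2\times3$ matrices $X$, and conjugation by $(h_1,h)$ sends $X$ to $h_1Xh^{-1}$. We have $\psi(X)=e(\operatorname{tr}(XJ))$ for the $3\times2$ matrix $J:=\left(\begin{smallmatrix}I_2\\0\end{smallmatrix}\right)$. The stabilizer of $J$ in $\SL_3$ is the group $U_4$ with free entries $25$ and $45$, and $U_2=U_3\rtimes U_4$. For $\delta\in\SL_2$, put $\delta':=\diag(\delta,1)\in\SL_3$. The element $(\delta,\delta')$ normalizes $U_3$ and $U_4$ and fixes $\psi$ on $U_3$. For $\delta=\left(\begin{smallmatrix}1&\alpha\\0&1\end{smallmatrix}\right)$ it equals
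\begin{gather*}
 u(\alpha):=u_{13}(\alpha)u_{24}(\alpha),
\end{gather*}
and it fixes $\psi$ on all of $U_2$. We write $N_r$ for the upper unitriangular subgroup of $\GL_r$.

\begin{lemma}
\label{la:bessel}
For $a=\diag(a_1,a_2,1,1,1)$ with $a_1,a_2>0$, we have
\begin{gather*}
 \int_0^1|\cS_\varphi(u(\alpha)a)|^2\,d\alpha\ll a_1a_2\,\cN_5(\varphi)^2 .
\end{gather*}
\end{lemma}

\begin{proof}
Let $g\in\GL_5(\RR)$. For $\gamma\in\SL_3(\ZZ)$, the number $\cF_\varphi((1,\gamma)g)$ is the Fourier coefficient of $u\mapsto\varphi(ug)$ on the torus $U_3(\ZZ)\backslash U_3(\RR)$ at the frequency $\gamma^{-1}J$. Different cosets $U_4(\ZZ)\gamma$ give different frequencies. By Bessel's inequality,
\begin{gather*}
 \sum_{\gamma\in U_4(\ZZ)\backslash\SL_3(\ZZ)}|\cF_\varphi((1,\gamma)g)|^2\le\|\varphi\|_\infty^2 .
\end{gather*}
Take $g=(h_1,h)a$ and integrate over $h\in\SL_3(\ZZ)\backslash\SL_3(\RR)$, which has finite volume. Uniformly in $h_1\in\SL_2(\RR)$, this gives
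\begin{gather}
\label{eq:firstbessel}
 \int_{U_4(\ZZ)\backslash\SL_3(\RR)}|\cF_\varphi((h_1,h)a)|^2\,dh\ll\|\varphi\|_\infty^2 .
\end{gather}

The function $\cF_\varphi$ is left invariant under $U_4(\ZZ)$ and under $(\delta,\delta')$ for $\delta\in\SL_2(\ZZ)$. Hence $\cS_\varphi((\delta,\delta')g)$ is the Fourier coefficient of $u\mapsto\cF_\varphi(ug)$ on $U_4(\ZZ)\backslash U_4(\RR)$ whose frequency is the last row of $\delta$. A second use of Bessel's inequality gives
\begin{gather*}
 \sum_{\delta\in N_2(\ZZ)\backslash\SL_2(\ZZ)}|\cS_\varphi((\delta,\delta')g)|^2\le\int_{U_4(\ZZ)\backslash U_4(\RR)}|\cF_\varphi(ug)|^2\,du .
\end{gather*}
We insert this into \eqref{eq:firstbessel}. For $\delta\in\SL_2(\RR)$, the map $h\mapsto\delta'h$ preserves the invariant measure on $U_4(\RR)\backslash\SL_3(\RR)$, so that $\delta'$ can be absorbed into $h$. Integrating over $h_1\in\SL_2(\ZZ)\backslash\SL_2(\RR)$, we find
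\begin{gather*}
 \int_{N_2(\ZZ)\backslash\SL_2(\RR)}\int_{U_4(\RR)\backslash\SL_3(\RR)}|\cS_\varphi((h_1,h)a)|^2\,dh\,dh_1\ll\|\varphi\|_\infty^2 .
\end{gather*}

Let $H\subset\SL_2(\RR)\times\SL_3(\RR)$ be the subgroup on which the entries $13$, $25$ and $45$ vanish. It has dimension~$8$. The elements $u(\alpha)b$ with $0\le\alpha<1$ and $b\in H$ parametrize an open subset of the domain of integration, and there the measure is $d\alpha\,db$ for a right Haar measure $db$ on $H$. Now replace $b$ by $aba^{-1}$. The root vectors of $H$ are $E_{31},E_{52},E_{54},E_{24},E_{42}$, so this multiplies $db$ by $(a_1a_2)^{-1}$. Therefore
\begin{gather*}
 \int_0^1\int_H|\cS_\varphi(u(\alpha)ab)|^2\,db\,d\alpha\ll a_1a_2\|\varphi\|_\infty^2 .
\end{gather*}
We apply this to the derivatives of $\varphi$ along $H$ of order at most $5$. Sobolev's inequality on a fixed neighborhood of the identity in $H$ then bounds the value at $b=1$.
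\end{proof}

\begin{proposition}
\label{prop:period}
For $a$ as in Lemma~\ref{la:bessel}, we have
\begin{gather*}
 \int_0^1|\Lambda_\varphi(u_{13}(\alpha)a)|^2\,d\alpha\ll a_1a_2^3\,\cN_{17}(\varphi)^2 .
\end{gather*}
\end{proposition}

\begin{proof}
Both $u_{32}(t)$ and $u_{24}(s)$ normalize $U_0$ and fix $\psi$ on it, and
\begin{gather}
\label{eq:commutator}
 u_{32}(t)u_{24}(s)=u_{34}(st)u_{24}(s)u_{32}(t).
\end{gather}
For $\sigma\in\ZZ$, it follows that $\cS_\varphi(u_{24}(\sigma)g)=\int_0^1e(\sigma t)\varphi_{U_0}(u_{32}(t)g)\,dt$. The sum of these Fourier coefficients over $\sigma$ is $\varphi_{U_0}(g)$. Hence $\Lambda_\varphi(g)=\int_\RR\cS_\varphi(u_{24}(s)g)\,ds$. After shifting and rescaling $s$, we get
\begin{gather}
\label{eq:exchange}
 \Lambda_\varphi(u_{13}(\alpha)a)=a_2\int_\RR\cS_\varphi\big(u(\alpha)a\,u_{24}(s)\big)\,ds .
\end{gather}

Put $g=u(\alpha)a\,u_{24}(s)$. By \eqref{eq:commutator}, the element $gu_{32}(t)g^{-1}$ lies in $U_2(\RR)$, and $\psi$ takes the value $e(-st)$ on it. Thus $\cS_{E_{32}\varphi}(g)=-2\pi is\,\cS_\varphi(g)$, and
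\begin{gather*}
 \cS_\varphi(g)=(1+s^2)^{-6}\cS_{\varphi'}(g),\qquad\text{where}\quad\varphi':=(1-E_{32}^2/4\pi^2)^6\varphi .
\end{gather*}
The right translate of $\varphi'$ by $u_{24}(s)$ has $\cN_5$-norm $O\big((1+|s|)^{10}\cN_{17}(\varphi)\big)$. We apply Lemma~\ref{la:bessel} to this translate and use Minkowski's inequality in \eqref{eq:exchange}.
\end{proof}

\section{Kloosterman twists of Hecke eigenvalues}
\label{sec:kloosterman}

For $m\ge1$ and a compactly supported function $G$, define
\begin{gather*}
 B(m;G):=\sum_{cn_2=m}\sum_{n_1}\frac{A(n_1,n_2)}{\sqrt n}\,\frac{S(n_1,1;c)}c\,G(n).
\end{gather*}
We will realize these sums as Fourier coefficients of the period in Proposition~\ref{prop:period}.

A smooth vector of $\Pi_\infty$, together with the normalized spherical vectors at the primes, gives a cusp form $\varphi$ on $\GL_5(\ZZ)\backslash\GL_5(\RR)$ and an archimedean Whittaker function $W$. Since cusp forms are bounded, $\cN_{17}(\varphi)$ is a continuous seminorm on the Fr\'echet space of smooth vectors.

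\begin{lemma}
\label{la:kirillov}
Let $\Omega\subset\RR\times\RR^\times\times\RR_{>0}$ be compact. There is a $j$ with the following property. For every smooth $\Phi$ supported in $\Omega$, there is a vector with $\cN_{17}(\varphi)\ll_\Omega\|\Phi\|_{C^j}$ and
\begin{gather}
\label{eq:kirillov}
 W(\diag(h,I_3))=e(h_{12}/h_{22})\,\Phi(h_{21},h_{22},\det h)\qquad\text{for all }h\in\GL_2(\RR).
\end{gather}
\end{lemma}

\begin{proof}
The right hand side, read as zero for $h_{22}=0$, is smooth, transforms on the left by the standard character of $N_2(\RR)$, and has compact support modulo $N_2(\RR)$. Since $N_2\backslash\GL_2$ is a closed submanifold of $N_4\backslash\GL_4$, it extends to a function on $\GL_4(\RR)$ with the same three properties relative to $N_4(\RR)$. By \cite[Proposition~5]{Ja}, every such function has the form $W(\diag(\,\cdot\,,1))$. The vectors satisfying \eqref{eq:kirillov} for some $\Phi$ supported in $\Omega$ form a closed subspace. It therefore maps continuously onto the Fr\'echet space of these $\Phi$, and the bound follows from the open mapping theorem.
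\end{proof}

\begin{proposition}
\label{prop:unfold}
Let $C,R>0$, and let $\Phi$ and $j$ be as in Lemma~\ref{la:kirillov}. For $t,D>0$, set
\begin{gather*}
 K(t,D):=D^{-3/2}\int_\RR e\Big(-\frac D{tv}-\frac v{tR^2}\Big)\Phi(t,v,D)\,dv .
\end{gather*}
Then
\begin{gather*}
 \sum_{m\ge1}\Big|B\Big(m;\,n\mapsto K\Big(\frac m{RC},\frac n{C^2}\Big)\Big)\Big|^2\ll_\Omega R^4\|\Phi\|_{C^j}^2 .
\end{gather*}
\end{proposition}

\begin{proof}
Choose $\varphi$ as in Lemma~\ref{la:kirillov}. The group $U_1$ is the semidirect product of $u_{12}(\,\cdot\,)$ and the unipotent radical of the standard parabolic subgroup of type $(3,1,1)$. The $\psi$-coefficient of a cusp form along this radical is the sum of its adelic Whittaker function over $N_2(\QQ)\backslash\GL_2(\QQ)$, see \cite[Lecture~5]{Co}. By Shintani's formula for the spherical Whittaker functions, we obtain
\begin{gather*}
 \Lambda_\varphi(g)=\sum_{n_1,n_2\ge1}\frac{A(n_1,n_2)}{n_1^2n_2^3}\sum_{\delta\in N_2(\ZZ)\backslash\GL_2(\ZZ)}\int_0^1W\Big(\diag\big(\left(\begin{smallmatrix}n_1n_2&\\&n_2\end{smallmatrix}\right)\delta\left(\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right),I_3\big)g\Big)e(-x)\,dx .
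\end{gather*}
Take $g=u_{13}(\alpha)a$ with $a_1=1/RC$ and $a_2=R/C$. Let $(c,d)$ be the last row of $\delta$. Moving $u_{13}(\alpha)$ to the left produces the factor $e(\alpha cn_2)$. By \eqref{eq:kirillov}, the sum is then finite, and only $\det\delta=1$ contributes.

We compute the coefficient $\Lambda_m$ of $e(\alpha m)$ for $m\ge1$. Here $c=m/n_2>0$, and modulo $N_2(\ZZ)$ we have
\begin{gather*}
 \delta=\begin{pmatrix}1&\ov d/c\\&1\end{pmatrix}\begin{pmatrix}&-1/c\\c&\end{pmatrix}\begin{pmatrix}1&d/c\\&1\end{pmatrix}.
\end{gather*}
The sum over $d$ in a fixed class modulo $c$ extends the integral to $\RR$, and the sum over the classes gives $S(n_1,1;c)$. What remains is the integral over $x\in\RR$ of $e(-x)$ times \eqref{eq:kirillov} at
\begin{gather*}
 h=\begin{pmatrix}0&-na_2/m\\ma_1&ma_2x\end{pmatrix}.
\end{gather*}
With $t=ma_1$, $v=ma_2x$ and $D=\det h=n/C^2$, this integral equals $(ma_2)^{-1}D^{3/2}K(t,D)$. Since $n_1^2n_2^3m=n^2c$, we conclude that
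\begin{gather*}
 \Lambda_m=R^{-1}C^{-2}B\big(m;\,n\mapsto K(m/RC,n/C^2)\big).
\end{gather*}
By Proposition~\ref{prop:period}, the sum of the $|\Lambda_m|^2$ is $O(R^2C^{-4}\|\Phi\|_{C^j}^2)$, as required.
\end{proof}

For $Z\asymp C$, the next bound is what square root cancellation in the sum over $n_1$ would give.

\begin{theorem}
\label{thm:kloosterman}
Let $C,Z>0$, and let $w$ be a cutoff. Set $G_m(n):=J_{\kappa-1}(4\pi\sqrt n/m)\,w(n/C^2)$. Then
\begin{gather*}
 \sum_{Z\le m<2Z}|B(m;G_m)|^2\ll\min\big(1,(C/Z)^2\big).
\end{gather*}
\end{theorem}

\begin{proof}
First suppose that $R:=Z/C>\frac12$. Fix $\beta_1,\beta_2\in C_c^\infty(\RR_{>0})$ with $\beta_1=1$ on $[1,2]$ and $\int\beta_2=1$. The functions
\begin{gather*}
 \Phi(t,v,D):=e\Big(\frac D{tv}+\frac v{tR^2}\Big)\beta_1(t)\beta_2(v)D^{3/2}w(D)
\end{gather*}
have support in a fixed compact set, and their derivatives are bounded uniformly in $R$. We have $K(t,D)=w(D)$ for $1\le t\le2$. Proposition~\ref{prop:unfold} shows that
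\begin{gather*}
 \sum_{Z\le m<2Z}\big|B\big(m;\,n\mapsto w(n/C^2)\big)\big|^2\ll R^4 .
\end{gather*}
Now $R^{\kappa-1}G_m(n)$ is a smooth function of $(n/C^2,m/Z)$ with bounded derivatives. Separation of variables gives the bound $R^{4-2(\kappa-1)}\ll R^{-2}$.

Next suppose that $Z\le C/2$. We use Proposition~\ref{prop:unfold} with $R=1$. Fix an even $\beta\in C_c^\infty(\RR)$ that equals $1$ on $[0,1]$ and is non-increasing on $\RR_{>0}$. The map $v\mapsto z:=\sqrt v-\sqrt{D/v}$ is a diffeomorphism from $\RR_{>0}$ to $\RR$, and $D/v+v=2\sqrt D+z^2$. Set
\begin{gather*}
 \Phi(t,v,D):=\beta(t)\beta(z)\frac{\partial z}{\partial v}D^{3/2}w(D)
\end{gather*}
for $v>0$, and $\Phi:=0$ for $v<0$. Then
\begin{gather*}
 K(t,D)=e(-2\sqrt D/t)\,I(t)\,w(D),\qquad\text{where}\quad I(t):=\int_\RR\beta(z)e(-z^2/t)\,dz .
\end{gather*}
The imaginary part of $I(t)$ is $-\int_0^\infty\beta(\sqrt y)y^{-1/2}\sin(2\pi y/t)\,dy$. It is negative because the weight decreases. By stationary phase, $|I(t)|^2\sim t/2$ as $t\to0$. Hence $|I(t)|^2\gg t$ for $0<t\le1$. Using $\Phi(t,-v,D)$ instead reverses the sign of the phase and conjugates $I(t)$. Since $I(m/C)$ does not depend on $n$, we obtain for both signs
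\begin{gather*}
 \sum_{m\le C}\frac mC\,\Big|B\Big(m;\,n\mapsto e\Big(\pm\frac{2\sqrt n}m\Big)w\Big(\frac n{C^2}\Big)\Big)\Big|^2\ll1 .
\end{gather*}
By \eqref{eq:bessel}, the function $G_m(n)$ is a sum of two terms, each of which is $(m/C)^{1/2}e(\pm2\sqrt n/m)$ times a smooth function of $(n/C^2,m/Z)$ with bounded derivatives. Separation of variables finishes the proof.
\end{proof}

\section{A first mean value estimate}
\label{sec:first}

Fix a smooth function $V$ with $V=1$ on $[0,1]$ and $V=0$ on $[2,\infty)$. Also fix a cutoff $w_0$ such that $\sum_Yw_0(x/Y)=1$ for $x>0$, where $Y$ runs through the integral powers of $2$. Define
\begin{gather*}
 \cM_1(p):=\sum_{f\in H_\kappa(p)}\omega_f\sum_{p\nmid n_2}\sum_{n_1}\frac{A(n_1,n_2)\rho_f(n_1)}{\sqrt n}\,V\Big(\frac nX\Big).
\end{gather*}

\begin{proposition}
\label{prop:first}
If $P^2\le X\le P^3$, then $\|\cM_1-c_\Pi\|_P^2\ll X^{1/2}P^{-1+\eps}$.
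\end{proposition}

\begin{proof}
Errors of size $O(P^{-1/2+\eps})$ for each $p$ are admissible. The function $V(n/X)$ is a sum of $O(\log2P)$ pieces $w_0(n/Y)V(n/X)$. By Lemma~\ref{la:old}, we may therefore add the oldforms and apply \eqref{eq:pet1}.

We also add the terms with $p\mid n_2$, using for them the right hand side of \eqref{eq:pet1} without the condition $p\mid c$. By the Petersson formula of level one and Deligne's bound, that expression is $O(n_1^\eps)$. The added terms thus contribute
\begin{gather*}
 \ll P^\eps\sum_{p\mid n_2}\ \sum_{n_1\le2X/n_2^2}\frac1{n_2\sqrt{n_1}}\ll X^{1/2}P^{-2+\eps},
\end{gather*}
which is admissible. The pairs $(n_2,c)$ that now occur are exactly those with $p\mid cn_2$. Since $\sqrt{n_1}/c=\sqrt n/cn_2$, we arrive at
\begin{gather*}
 \cM_1(p)=\sum_{n_2}\frac{A(1,n_2)}{n_2}V\Big(\frac{n_2^2}X\Big)+2\pi i^{-\kappa}\sum_{p\mid m}B\Big(m;\,n\mapsto J_{\kappa-1}\Big(\frac{4\pi\sqrt n}m\Big)V\Big(\frac nX\Big)\Big)+O(P^{-1/2+\eps}).
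\end{gather*}
By Mellin inversion and Lemma~\ref{la:mainterm}, the first sum is $c_\Pi+O(X^{-1/4+\eps})$.

In the second sum, take the piece of $V$ with $Y=C^2\le2X$, and restrict $m$ to a dyadic range $Z\le m<2Z$. This range contains at most $2Z/P$ multiples of $p$, and each $m$ in it has $O(\log2Z)$ prime factors. By the Cauchy-Schwarz inequality and Theorem~\ref{thm:kloosterman},
\begin{gather*}
 \sum_{P<p\le2P}\Big|\sum_{\substack{Z\le m<2Z\\p\mid m}}B(m;G_m)\Big|^2\ll\frac ZP\log(2Z)\min\big(1,(C/Z)^2\big).
\end{gather*}
We sum the square roots of these bounds over $Z$ and $C$.
\end{proof}

\section{A second mean value estimate}
\label{sec:second}

The other half of the approximate functional equation carries the sign $\eta_f$. It leads to the Kloosterman sums in \eqref{eq:pet2}, whose moduli are small enough for the Dirichlet twists of $\Pi$ to be of use.

\begin{lemma}
\label{la:euler}
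For squarefree $d$ and any $n_2\ge1$, we have
\begin{gather*}
 \sum_{n_1}\ov{A(n_1,n_2)}\,S(n_1,0;d)\,n_1^{-s}=L(s,\wt\Pi)\sum_{r\mid(dn_2)^5}b(r)r^{-s},\qquad b(r)\ll(dn_2)^\eps\gcd(r,d).
\end{gather*}
\end{lemma}

\begin{proof}
The left hand side is an Euler product, which agrees with $L(s,\wt\Pi)$ at the primes not dividing $dn_2$. Let $\ell\mid dn_2$, and let $\ell^a$ be the exact power of $\ell$ in $n_2$. Set $H(t):=\sum_jA(\ell^j,\ell^a)t^j$ and $\Delta(t):=\prod_i(1-x_it)$. In terms of the complete symmetric polynomials, $A(\ell^j,\ell^a)=h_{j+a}h_a-h_{j+a+1}h_{a-1}$. Hence $\Delta H$ is a polynomial of degree at most $4$ with coefficients $O((a+1)^{O(1)})$. This settles the case $\ell\nmid d$. If $\ell\mid d$, the Ramanujan sum replaces $H$ by $(\ell-1)H-\ell H(0)$. Multiplied by $\Delta$, this is a polynomial of degree at most $5$ with constant term $-H(0)$ and other coefficients $O(\ell(a+1)^{O(1)})$.
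\end{proof}

\begin{proposition}
\label{prop:second}
If $Y\le P^3$, then
\begin{gather*}
 \Big\|\sum_{f\in H_\kappa(p)}\omega_f\eta_f\wt\cL(f)\Big\|_P^2\ll P^\eps\Big(1+\frac Y{P^2}\Big).
\end{gather*}
\end{proposition}

\begin{proof}
By Lemma~\ref{la:old} and \eqref{eq:pet2}, it suffices to bound the sum of the norms $\|\Sigma_Z\|_P$ over $Z=1,2,4,\dots$, where
\begin{gather*}
 \Sigma_Z(p):=\frac1{\sqrt p}\sum_{\substack{Z\le cn_2<2Z\\p\nmid cn_2}}\sum_{n_1}\frac{\ov{A(n_1,n_2)}}{\sqrt{n_1}}\,\frac{S(n_1,\ov p;c)}{cn_2}\,w\Big(\frac nY\Big)J_{\kappa-1}\Big(\frac{4\pi\sqrt{n_1}}{c\sqrt p}\Big).
\end{gather*}
Set $Z_0:=\sqrt{Y/P}\le P$, $T_0:=Z_0/Z$ and $T:=1+T_0$. In $\Sigma_Z$, the number $x=\sqrt{n_1}/c\sqrt p$ lies in $[T_0/3,2T_0]$. We multiply the Bessel function by a fixed smooth function of $x/T_0$ that is supported in $[\frac14,3]$ and equals one on $[\frac13,2]$. Mellin inversion then gives, for these $x$,
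\begin{gather}
\label{eq:mellin}
 J_{\kappa-1}(4\pi x)=\int_\RR h(t)x^{2it}\,dt,\qquad h(t)\ll_B\min(T_0^3,T_0^{-1})\,(1+|t|/T)^{-B}.
\end{gather}
For $T_0\le1$, the bound follows by partial integration, because $\kappa-1\ge3$. For $T_0>1$, insert \eqref{eq:bessel}, and use the second derivative test if $|t|\asymp T_0$ and partial integration otherwise.

Next we expand the Kloosterman sum in the characters modulo $c$. Let such a character be induced by the primitive character $\chi$ modulo $q$, and write $c=qd$. Its Gau\ss\ sum is $\mu(d)\chi(d)G_\chi$, where $G_\chi$ is the Gau\ss\ sum of $\chi$. With Euler's function $\phi$, this leads to
\begin{gather}
\label{eq:characters}
 S(n_1,\ov p;c)=\frac1{\phi(c)}\sum_{\substack{qd=c\\\gcd(q,d)=1}}\mu(d)\,S(n_1,0;d)\sumprim_{\chi(q)}G_\chi^2\,\chi(d)^2\,\ov\chi(n_1)\chi(p).
\end{gather}
Combining \eqref{eq:mellin} and \eqref{eq:characters}, we get
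\begin{gather*}
 |\Sigma_Z(p)|\le\frac1{\sqrt P}\sum_{dn_2\le2Z}\mu(d)^2\,\Big|\sum_{q\le Q}\,\sumprim_{\chi(q)}\int_\RR h(t)\,\xi_{d,n_2}(\chi,t)\,M_{d,n_2}(\chi,t)\,\chi(p)p^{-it}\,dt\Big| .
\end{gather*}
Here $Q:=2Z/dn_2$, the coefficients $\xi_{d,n_2}(\chi,t)\ll Z^{\eps-1}d^{-1}$ do not depend on $p$, and
\begin{gather*}
 M_{d,n_2}(\chi,t):=\sum_{n_1}\frac{\ov{A(n_1,n_2)}\,S(n_1,0;d)\,\ov\chi(n_1)}{n_1^{1/2-it}}\,w\Big(\frac nY\Big).
\end{gather*}
The condition $p\nmid q$ is contained in $\chi(p)$, and the condition $p\nmid dn_2$ was dropped after taking absolute values.

Consider the range $|t|\le T$. We decompose $M_{d,n_2}$ by Lemma~\ref{la:euler} and apply Lemma~\ref{la:meansquare} to $\wt\Pi$, with $M=Y/rn_2^2$. Since $\gcd(r,d)\le\min(d,\sqrt{rd})$, we find
\begin{align*}
 \Big(\sum_{q\le Q}\,\sumprim_{\chi(q)}\int_{-T}^T|M_{d,n_2}(\chi,t)|^2dt\Big)^{1/2}
 &\ll(PZ)^\eps\sum_{r\mid(dn_2)^5}\frac{\gcd(r,d)}{\sqrt r}\Big(Q^2T+\frac{(QT)^5rn_2^2}Y\Big)^{1/2}\\
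 &\ll\frac{(PZ)^\eps}{d^{1/2}n_2}\Big(Z^2T+\frac{(ZT)^5}Y\Big)^{1/2}.
\end{align*}
For fixed $d$ and $n_2$, we estimate the mean square over $p$ by the dual form of \eqref{eq:sieve}, which costs a factor $O(P+Z^2T)$. Then we sum the norms over $d$ and $n_2$, using $\sum d^{-3/2}n_2^{-1}\ll\log4Z$. The ranges $2^{i-1}T<|t|\le2^iT$ are treated in the same way, and their bounds are summable by the decay of $h$. The result is
\begin{gather*}
 \|\Sigma_Z\|_P^2\ll(PZ)^\eps\Big(1+\frac{Z^2T}P\Big)\min(T_0^6,T_0^{-2})\Big(T+\frac{Z^3T^5}Y\Big).
\end{gather*}
Note that $Z_0^3/Y=Z_0/P\le1$. If $T_0\ge1$, then $ZT\asymp Z_0$, and the right hand side is $O\big((PZ)^\eps(1+Z_0^2/P)\big)$. This case occurs for $O(\log2P)$ values of $Z$. If $T_0<1$, then $T\asymp1$, and the right hand side is
\begin{gather*}
 \ll(PZ)^\eps\Big(1+\frac{Z_0^2}P\Big)T_0^{-2}\cdot T_0^6\cdot T_0^{-3}=(PZ)^\eps\Big(1+\frac{Z_0^2}P\Big)\frac{Z_0}Z .
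\end{gather*}
Hence the sum over $Z$ converges. As $Z_0^2/P=Y/P^2$, the claim follows.
\end{proof}

\section{The first moment and the standard $L$-function}
\label{sec:final}

We now balance the estimates of Sections~\ref{sec:first} and~\ref{sec:second}. Set
\begin{gather*}
 \cM(p):=\sum_{f\in H_\kappa(p)}\omega_f\,L(\tfrac12,\Pi\times f).
\end{gather*}

\begin{theorem}
\label{thm:general}
Let $\Pi$ be a cuspidal automorphic representation of $\GL_5$ over $\QQ$ with trivial central character that is unramified and tempered at every prime. Let $\kappa\ge4$ be even, and let $c_\Pi\ne0$ be as in Lemma~\ref{la:mainterm}. Then
\begin{gather*}
 \sum_{p\le P}|\cM(p)-c_\Pi|^2\ll P^{1/3+\eps}.
\end{gather*}
In particular, for $0\le\delta<\frac13$ we have $|\cM(p)-c_\Pi|\le\frac12|c_\Pi|p^{-\delta}$ for all but $O(P^{1/3+2\delta+\eps})$ primes $p\le P$. If $\Pi$ is self-dual, then $c_\Pi>0$, and $L(\frac12,\Pi\times f)\ll p^{7/6+\eps}$ for every $p$ and every $f\in H_\kappa(p)$.
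\end{theorem}

\begin{proof}
Let $P<p\le2P$ and $X:=P^{8/3}$. The Mellin transform $\wt V$ has a single pole, at $0$, with residue $1$. Shifting the contour in $\int L(\frac12+u,\Pi\times f)\wt V(u)X^u\,du$ and applying \eqref{eq:fe}, we obtain
\begin{gather*}
 \cM(p)=\cM_1(p)+\sum_{f\in H_\kappa(p)}\omega_f\eta_f\sum_{p\nmid n_2}\sum_{n_1}\frac{\ov{A(n_1,n_2)}\rho_f(n_1)}{\sqrt n}\,V^*\Big(\frac{nX}{p^5}\Big),
\end{gather*}
where, for any $\sigma>0$,
\begin{gather*}
 V^*(y):=-\frac1{2\pi i}\int_{\Re u=\sigma}\wt V(-u)\gamma(\tfrac12-u)y^{-u}\,du,\qquad y^j(V^*)^{(j)}(y)\ll_{j,\sigma}y^{-\sigma}.
\end{gather*}
Split the last sum with the functions $w_0(n/Y)$. The pieces with $Y>P^{7/3+\eps}$ are negligible. In the $O(\log2P)$ others, $w_0(n/Y)V^*(nX/p^5)$ is a smooth function of $(n/Y,p/P)$ with derivatives $O(P^\eps)$. We separate the variables and apply Proposition~\ref{prop:second}. Together with Proposition~\ref{prop:first}, this gives
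\begin{gather*}
 \|\cM-c_\Pi\|_P^2\ll P^\eps\Big(\frac{X^{1/2}}P+\frac{P^3}X\Big)\ll P^{1/3+\eps}.
\end{gather*}
The first claim follows by dyadic summation, and the second is an immediate consequence.

Suppose that $\Pi$ is self-dual. It is orthogonal, since $5$ is odd, while $f$ is symplectic. By Lapid's theorem \cite{La}, the central value of the Rankin-Selberg $L$-series of such a pair is non-negative. Hence $\cM(p)\ge0$, which forces $c_\Pi>0$. A single term of the variance gives $\cM(p)\ll p^{1/6+\eps}$, and therefore
\begin{gather*}
 0\le L(\tfrac12,\Pi\times f)\le\omega_f^{-1}\cM(p)\ll p^{7/6+\eps}. \qedhere
\end{gather*}
\end{proof}

By \cite{Ki2,KSh} and Deligne's bound, Theorem~\ref{thm:general} applies to the symmetric fourth power of any cuspidal holomorphic eigenform for $\SL_2(\ZZ)$. We return to Siegel modular forms.

\begin{proof}[Proof of the Main Theorem]
By \cite{PSS}, the standard $L$-series of $F$ is that of a self-dual cuspidal representation $\Pi$ of $\GL_5$ with trivial central character that is unramified at every prime. Since $F$ is not in the Maa\ss\ space, $\Pi$ is tempered at every prime by Weissauer's theorem \cite{We}. We have $L(s,F\times f)=L(s,\Pi\times f)$. All three statements now follow from Theorem~\ref{thm:general}, the last one with $\delta=0$.
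\end{proof}

Finally, we record what this means for the coefficients of the Rankin convolution. Kohnen conjectured that $\langle\phi_m,\phi_m\rangle\ll m^{k-1+\eps}$, and the best bound known to us is $m^{k-2/3+\eps}$, due to Wang and Yi \cite{WY}.

\begin{corollary}
\label{cor:FJ}
Let $F$ be as in the Main Theorem, of even weight $k$. Assume the refined Gan-Gross-Prasad conjecture for Fourier-Jacobi periods in genus $2$, as stated in \cite[Conjecture~1]{PPSS}. Then $\langle\phi_p,\phi_p\rangle\ll p^{k-5/6+\eps}$ for all primes $p$, and $\langle\phi_p,\phi_p\rangle\asymp p^{k-1}$ for all but $O(P^{1/3+\eps})$ primes $p\le P$.
\end{corollary}

\begin{proof}
Let $p$ be odd and $\kappa=2k-2$. Let $h_\mu$, for $\mu$ modulo $2p$, be the theta components of $\phi_p$, and set $h(z):=\sum_\mu h_\mu(4pz)$. Under the conjecture, \cite[Theorem~1.1]{PPSS} gives for the Petersson norm, normalized by the index,
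\begin{gather*}
 \langle h,h\rangle=\frac{C_F}{p+1}\sum_{\substack{f\in H_\kappa(p)\\\eta_f=1}}\frac{L(\frac12,F\times f)}{L(1,\Sym^2f)}+O\Big(\frac1p\Big)
\end{gather*}
with a constant $C_F>0$. The archimedean parameter of $\Pi$ is the sum of the trivial character and the parameters of the discrete series of weights $2k-1$ and $2k-3$. They contribute $(-1)^{k-1}$, $-1$ and $1$ to $\gamma(\frac12)$, so that $\gamma(\frac12)=1$. By \eqref{eq:fe}, the condition $\eta_f=1$ can be omitted. Thus $\langle h,h\rangle=C_F'\frac p{p+1}\cM(p)+O(1/p)$ with $C_F'>0$.

It remains to show that $\langle\phi_p,\phi_p\rangle\asymp p^{k-1}\langle h,h\rangle$. By \cite[Theorem~5.3]{EZ}, the mean value of $y^{k-1/2}\sum_\mu|h_\mu|^2$ is a constant times $p^{1/2}\langle\phi_p,\phi_p\rangle$. This mean value and that of $y^{k-1/2}|h|^2$ are the limits of the averages over $0\le x\le1$ as $y\to0$. Since $k$ is even and $p$ is prime, each Fourier coefficient of $h$ is the sum of at most two equal coefficients of the $h_\mu$. By Parseval's identity, the first mean value is $(4p)^{k-1/2}$ times the second, up to a factor of at most $2$. Now apply Theorem~\ref{thm:general}.
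\end{proof}

\end{document}
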